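\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{$\boldsymbol{C^0}$-Rigidity of Legendrians and Coisotropics via Non-negative Isotopies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short, self-contained proof of the theorem of Asano--Ike--Kuo--Li that a contact homeomorphism takes a coisotropic submanifold to a coisotropic submanifold whenever the image is smooth. The argument takes place in a single Darboux chart. It therefore applies to arbitrary contact manifolds, rather than to cosphere bundles alone, and needs no hypothesis on conformal factors. The only rigidity input is the classical fact that a non-negative contact isotopy cannot push the front of the zero section entirely below its original height at any point. We include an elementary proof of that fact.
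\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Context and background}
The purpose of this paper is to derive the $C^0$-rigidity of contact coisotropic submanifolds directly from the order structure on Legendrians.

Humili\`ere--Leclercq--Seyfaddini \cite{HLS} proved that smooth images of coisotropic submanifolds under symplectic homeomorphisms are coisotropic. The contact analogue is harder, because uniform convergence of contactomorphisms gives no control of their conformal factors, and hence no control of the size of a conjugated Hamiltonian. Rosen--Zhang \cite{RZ} proved it when the conformal factors converge uniformly, and Usher \cite{Usher} when they have uniform local lower bounds. After work of Nakamura \cite{Nakamura} and Stoki\'c \cite{Stokic22} and their own work in dimension three, Dimitroglou Rizell--Sullivan \cite{DRS} settled the case of properly embedded Legendrians, for sequences supported in a fixed compact set. Serraille--Stoki\'c \cite{SS} treated characteristic foliations of surfaces in dimension three.

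Asano--Ike--Kuo--Li \cite[Theorem 1.1]{AIKL} proved the statement for all locally closed coisotropics in a cosphere bundle, asking only that each conformal factor be bounded. They quantize $C^0$-small contactomorphisms using Guillermou's work on nearby Lagrangians \cite{Guillermou}, take a limit of the resulting sheaf kernels in an interleaving distance, show that the limit is invertible, and apply the $\gamma$-coisotropicity theorem of Guillermou--Viterbo \cite{GV}. The proof below uses no sheaves and no Floer theory. Its inputs are the local normal form for Legendrians and the fact that spheres are not contractible.

\subsection{Main results and applications}
Throughout, $(Y,\xi=\ker\alpha)$ is a co-oriented contact manifold of dimension $2m+1\geq 3$.\footnote{In dimension one, $\xi=0$ and every submanifold is coisotropic.} As in \cite{AIKL}, contactomorphisms preserve the co-orientation. A \emph{contact homeomorphism} is a homeomorphism $\varphi_\infty$ of $Y$ that is a limit of contactomorphisms $\varphi_n$, uniformly on compact sets. Submanifolds are smooth, embedded and without boundary, but need not be closed subsets. Following Huang \cite{Huang}, a submanifold $C$ is \emph{coisotropic} if for every $x\in C$ the subspace $T_xC\cap\xi_x$ contains its $d\alpha$-orthogonal in $\xi_x$.

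\begin{theorem}\label{thm:main}
Let $\varphi_\infty$ be a contact homeomorphism of $(Y,\xi)$ and let $C\subseteq Y$ be a coisotropic submanifold. If $\varphi_\infty(C)$ is a smooth submanifold, then it is coisotropic.
\end{theorem}

\begin{remark}
For $Y=S^*M$ this contains \cite[Theorem 1.1]{AIKL}, and it removes the assumptions made there on the metric and on the conformal factors.\footnote{Like that theorem, ours is incompatible with the example announced in \cite{Stokic24}. The current version of that preprint reports a gap in the construction.} Legendrians are the coisotropics of dimension $m$, so their smooth images are Legendrian. This answers \cite[Question 1.1]{Usher}. Since every vector in $\xi$ is tangent to a Legendrian, it also recovers the theorem of M\"uller--Spaeth \cite{MS} that a contact homeomorphism which is a diffeomorphism preserves $\xi$. The further results of \cite{AIKL}, such as those on Maslov data and categories of sheaves, are not reproved here.
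\end{remark}

We deduce Theorem~\ref{thm:main} from a statement in which the image need not be smooth. Write $\psi_H^t$ for the local flow of a contact Hamiltonian $H$.

\begin{theorem}\label{thm:main-flow}
Let $\varphi_\infty$ be a contact homeomorphism of $(Y,\xi)$, let $\Lambda\subseteq Y$ be a Legendrian submanifold, and let $H\in C^\infty(Y)$ vanish on $\varphi_\infty(\Lambda)$. For every $y\in\varphi_\infty(\Lambda)$, we have $\psi_H^t(y)\in\varphi_\infty(\Lambda)$ when $|t|$ is small enough.
\end{theorem}

\begin{remark}
This is the invariance property enjoyed by singular supports of sheaves \cite[Section 6.5]{KS}. The symplectic proof in \cite{HLS} also proceeds through the dynamics of Hamiltonians that vanish on the submanifold.
\end{remark}

The proof rests on the fact that conjugation preserves the \emph{sign} of a Hamiltonian, whatever it does to the size. In a chart, $\Lambda$ is the zero section $Z$ of $J^1\bR^m$. For suitable $\epsilon_n\to0$, both $\epsilon_n-H$ and $\epsilon_n+H$ are positive on $\varphi_n(\Lambda)$. After a cut-off and conjugation by $\varphi_n$, their time-one maps become contactomorphisms $u_n$ and $v_n$ that both move $Z$ upwards, while $u_nv_n\to\id$ uniformly. Suppose that $u_n(Z)$ avoided a fixed ball centered on $Z$. Raising a bump inside the ball would then leave $u_n(Z)$ unchanged. So $u_nv_n(Z)$ would lie above a bump of fixed height, which is impossible.

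The closest earlier argument is that of Dimitroglou Rizell--Sullivan \cite{DRS}, itself inspired by \cite{Stokic22}. The use of non-negative isotopies in this problem comes from there, as does the device of gaining positivity by a small Reeb push. They construct a positive loop of a whole closed non-Legendrian submanifold; working instead with the pair $\epsilon_n\pm H$ and a bump makes the argument local. Inserting a map supported in an avoided ball is the familiar mechanism behind energy--capacity inequalities, as in \cite{Viterbo}. The passage from Legendrians to coisotropics is due to Usher \cite{Usher}. The comparison theorem of Section~\ref{sec:order} is classical, and we credit it there.

\section{Non-negative Isotopies}\label{sec:order}

This section concerns only smooth objects. We define an order relation and prove the comparison theorem for it, Theorem~\ref{thm:comparison}.

\subsection{Contact Hamiltonians and the order relation}
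The contact vector field $X_H$ of a function $H$ is determined by
\begin{equation}\label{eq:hamiltonian}
\alpha(X_H)=H,\qquad d\alpha(X_H,\cdot)|_\xi=-dH|_\xi .
\end{equation}
If $\varphi^*\alpha=e^h\alpha$, then the flow $\varphi^{-1}\psi_H^t\varphi$ has Hamiltonian $e^{-h}(H\circ\varphi)$. The same formula holds for time-dependent Hamiltonians.

Our model is $J^1\bR^m=\bR^{2m+1}$, with coordinates $(q,p,z)$ and contact form $\alpha_0=dz-p\cdot dq$. For $f\in C^\infty(\bR^m)$ put $j^1f=\{(q,df(q),f(q))\}$, and let $Z=j^10$ be the zero section.

\begin{definition}
For subsets $A,B\subseteq J^1\bR^m$, we write $A\preceq B$ if $B=\theta_1(A)$ for a contact isotopy $(\theta_t)_{t\in[0,1]}$, with $\theta_0=\id$, generated by a compactly supported Hamiltonian $G_t\geq0$.
\end{definition}

Concatenation of isotopies shows that $\preceq$ is transitive. Conjugation shows that
\begin{equation}\label{eq:invariance}
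A\preceq B\ \Longrightarrow\ g(A)\preceq g(B)\qquad\text{for every contactomorphism $g$ of $J^1\bR^m$.}
\end{equation}

\begin{lemma}\label{lem:sign}
If $G\in C_c^\infty(J^1\bR^m)$ is non-negative on a neighborhood of $Z$, then $Z\preceq\psi_G^1(Z)$.
\end{lemma}

\begin{proof}
The flow of $G$ preserves $X_G$ and the co-orientation, so it preserves the sign of $G=\alpha_0(X_G)$. Hence $G\geq0$ on an open neighborhood $O$ of the closed set $A=\bigcup_{t\in[0,1]}\psi_G^t(Z)$. Take a smooth function $\chi\geq0$ that is supported in $O$ and equals $1$ near $A$. Then $\chi G\geq0$ everywhere, and $\psi^1_{\chi G}=\psi^1_G$ on $Z$.
\end{proof}

\subsection{Comparison of fronts}
The next theorem is a form of the monotonicity results of Bhupal \cite{Bhupal}, Colin--Ferrand--Pushkar \cite{CFP} and Chernov--Nemirovski \cite{CN}. To keep the paper self-contained we prove it from scratch, using generating functions of broken trajectories in the manner of Chaperon \cite{Chaperon} and Chekanov \cite{Chekanov}.

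\begin{theorem}\label{thm:comparison}
If $j^1f\preceq L$, then $L$ contains a point $(0,p,z)$ with $z\geq f(0)$.
\end{theorem}

\begin{proof}
Applying \eqref{eq:invariance} to $(q,p,z)\mapsto(q,p-df(q),z-f(q))$, we may assume $f=0$. Thus $L=\theta_1(Z)$, where $\theta_t$ is generated by a compactly supported $G_t\geq0$. We construct a function $F$ whose critical values are heights of points of $L$ over $q=0$, and show that one of them is non-negative.

\smallskip
\emph{Step 1: short isotopies.} Suppose first that all the maps $\theta_t$ are $C^1$-close to the identity. Write $\theta_t(q,p,z)=(q',p',z')$ and $\theta_t^*\alpha_0=e^{h}\alpha_0$, and put
\[
b=z+p\cdot(q'-q).
\]
The map $(q,p,z)\mapsto(q',p,b)$ is $C^1$-close to the identity and equals it outside a compact set. So $(q',p,b)$ are global coordinates for each $t$, and we can write $z'=W_t(q',p,b)$. On $[0,1]\times J^1\bR^m$ we have
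\[
dz'-p'\cdot dq'=e^h(dz-p\cdot dq)+(G_t\circ\theta_t)\,dt,\qquad dz-p\cdot dq=db-p\cdot dq'-(q'-q)\cdot dp .
\]
The coefficient of $dt$ in the coordinates $(t,q',p,b)$ gives $\partial_tW_t=G_t\circ\theta_t\geq 0$. Since $W_0=b$, the function $W_1-b$ is non-negative and bounded.

\smallskip
\emph{Step 2: broken trajectories.} In general, subdivide the time interval to write $\theta_1=\sigma_{N-1}\circ\dots\circ\sigma_0$, where each $\sigma_j$ is the endpoint of an isotopy to which Step 1 applies. Let $W^j$ be the resulting function $W_1$, and write $\sigma_j^*\alpha_0=e^{h_j}\alpha_0$. Set $q_N=0$ and $z_0=0$. For $\eta=(q_j,p_j)_{0\leq j<N}\in\bR^{2mN}$, define recursively
\[
b_j=z_j+p_j\cdot(q_{j+1}-q_j),\qquad z_{j+1}=W^j(q_{j+1},p_j,b_j),\qquad F(\eta)=z_N .
\]
By Step 1 there is a constant $R$ such that
\begin{equation}\label{eq:quadratic}
Q\leq F\leq Q+R,\qquad\text{where } Q=\sum_{j=0}^{N-1}p_j\cdot(q_{j+1}-q_j).
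\end{equation}

Let $x_j$ be the point whose coordinates from Step 1, for the map $\sigma_j$, are $(q_{j+1},p_j,b_j)$. In the standard coordinates,
\[
x_j=\bigl(\hat q_j,\ p_j,\ z_j+p_j\cdot(\hat q_j-q_j)\bigr),\qquad \sigma_j(x_j)=(q_{j+1},\ \hat p_{j+1},\ z_{j+1}),
\]
for some smooth functions $\hat q_j,\hat p_{j+1}$ of $\eta$. Put $\hat p_0=0$ and $\beta_j=dz_j-\hat p_j\cdot dq_j$. Pulling back the identity $\sigma_j^*\alpha_0=e^{h_j}\alpha_0$ by $\eta\mapsto x_j$ gives
\[
\beta_{j+1}=e^{h_j(x_j)}\bigl(\beta_j+(\hat p_j-p_j)\cdot dq_j+(\hat q_j-q_j)\cdot dp_j\bigr).
\]
Since $\beta_0=0$ and $\beta_N=dF$, we obtain
\begin{equation}\label{eq:dF}
dF=\sum_{j=0}^{N-1}\lambda_j\bigl((\hat p_j-p_j)\cdot dq_j+(\hat q_j-q_j)\cdot dp_j\bigr),\qquad \lambda_j=\prod_{i=j}^{N-1}e^{h_i(x_i)}.
\end{equation}
At a critical point of $F$, therefore, $\hat p_j=p_j$ and $\hat q_j=q_j$ for all $j<N$. Then $x_0\in Z$ and $\sigma_j(x_j)=x_{j+1}$ for $j<N-1$, so that $(0,\hat p_N,F(\eta))=\theta_1(x_0)\in L$.

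Formula \eqref{eq:dF} also shows that $|dF|$ is a proper function. Indeed, the $\sigma_j$ have compact support. Hence the $\lambda_j$ are bounded away from zero, and the differences $\hat p_j-p_{j-1}$ and $\hat q_j-q_{j+1}$ are bounded, where $p_{-1}=0$. A bound on $|dF|$ thus bounds every $p_j-p_{j-1}$ and every $q_j-q_{j+1}$. As $p_{-1}=q_N=0$, it bounds $\eta$.

\smallskip
\emph{Step 3: a non-negative critical value.} Suppose that $F$ has no critical value in $[0,\infty)$. Since $|dF|$ is proper, there is $c<0$ such that $|dF|$ is bounded away from zero on $\{F\geq c\}$. The flow of $-\nabla F/|\nabla F|^2$ then deformation retracts $\bR^{2mN}$ onto $\{F\leq c\}$, so this set is contractible.

In suitable linear coordinates, $Q=|\eta_+|^2-|\eta_-|^2$ with $\eta_\pm\in\bR^{mN}$. By \eqref{eq:quadratic}, the sphere $S=\{\eta_+=0,\ |\eta_-|^2=R-c\}$ satisfies
\[
S\subseteq\{F\leq c\}\subseteq\{Q\leq c\}\subseteq\{\eta_-\neq0\}.
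\]
The last set retracts onto $S$. So $S$ is a retract of a contractible space, a contradiction.
\end{proof}

\section{\texorpdfstring{$C^0$}{C0}-Limits and Non-negative Isotopies}\label{sec:limits}

We now pass to uniform limits, first in the model space and then in $Y$, and prove Theorems~\ref{thm:main-flow} and~\ref{thm:main}.

\subsection{Limits in the jet space}
The following proposition is the central step.

\begin{proposition}\label{prop:limit}
Let $u_n,v_n$ be contactomorphisms of $J^1\bR^m$ with $Z\preceq u_n(Z)$ and $Z\preceq v_n(Z)$. Suppose that $u_n\to v^{-1}$ and $v_n\to v$ uniformly, where $v$ is a compactly supported homeomorphism. Then $v(0)\in Z$.
\end{proposition}

\begin{proof}
Otherwise $0$ lies outside the closed set $v^{-1}(Z)$. By uniform convergence, some open ball $B$ centered at $0$ is disjoint from $u_n(Z)$ for all large $n$.

Choose $f\in C_c^\infty(\bR^m)$ with $f(0)>0$ such that the compact set
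\[
A=\{(q,t\,df(q),tf(q))\mid q\in\supp f,\ t\in[0,1]\}
\]
lies in $B$. The Hamiltonian $f(q)$ generates the flow $(q,p+t\,df(q),z+tf(q))$. Multiply it by a function that is supported in $B$ and equals $1$ near $A$. The time-one map $g$ of the product is supported in $B$ and satisfies $g(Z)=j^1f$. Applying \eqref{eq:invariance} first to $g$ and then to $u_n$, we find for large $n$ that
\[
j^1f=g(Z)\ \preceq\ g(u_n(Z))=u_n(Z)\ \preceq\ u_n(v_n(Z)).
\]
By Theorem~\ref{thm:comparison}, the set $u_nv_n(Z)$ contains a point with $z\geq f(0)>0$. But $u_nv_n\to\id$ uniformly, because $v^{-1}$ is uniformly continuous, and $z=0$ on $Z$. This is a contradiction.
\end{proof}

\subsection{Images of Legendrians}
Let $\varphi_n\to\varphi_\infty$ be as in the definition of a contact homeomorphism. Then also $\varphi_n^{-1}\to\varphi_\infty^{-1}$ uniformly on compact sets \cite[Theorem 4]{Arens}.\footnote{Here is a proof. It suffices to show that $y_n\to y$ implies $\varphi_n^{-1}(y_n)\to x=\varphi_\infty^{-1}(y)$. Given a small closed ball $D$ centered at $x$, choose a connected neighborhood $O$ of $y$ whose closure misses $\varphi_\infty(\partial D)$. For large $n$, the connected set $\varphi_n^{-1}(O)$ misses $\partial D$ and contains both $x$ and $\varphi_n^{-1}(y_n)$. Hence $\varphi_n^{-1}(y_n)\in D$.}

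\begin{proof}[Proof of Theorem~\ref{thm:main-flow}]
By the local normal form for Legendrians \cite[Section 2.5]{Geiges}, a relatively compact open neighborhood $U$ of $\varphi_\infty^{-1}(y)$ can be identified with an open subset of $J^1\bR^m$, as a co-oriented contact manifold, so that $\varphi_\infty^{-1}(y)=0$ and $\Lambda\cap U=Z\cap U$.

Multiplying $H$ by a function equal to $1$ near $y$ does not change the trajectory of $y$ for small times. We may therefore assume that $H$ has compact support in $\varphi_\infty(U)$. It suffices to show that $\psi_H^1(y)\in\varphi_\infty(\Lambda)$ for every such $H$, since we may then replace $H$ by $tH$.

Choose $\rho\in C_c^\infty(\varphi_\infty(U))$ with $\rho\geq0$ and $\rho=1$ on $\supp H$. Since $H\circ\varphi_\infty$ vanishes on $\Lambda$, the positive numbers
\[
\epsilon_n=\frac1n+\sup_{\Lambda\cap U}|H\circ\varphi_n|
\]
tend to zero. Both functions $\epsilon_n\rho\pm H$ are non-negative on the open set $\{|H|<\epsilon_n\}$, which contains $\varphi_n(\Lambda\cap U)$. Define
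\[
u_n=\varphi_n^{-1}\circ\psi^1_{\epsilon_n\rho-H}\circ\varphi_n,\qquad
v_n=\varphi_n^{-1}\circ\psi^1_{\epsilon_n\rho+H}\circ\varphi_n,\qquad
v=\varphi_\infty^{-1}\circ\psi^1_H\circ\varphi_\infty .
\]
For large $n$ and for $n=\infty$, the sets $\varphi_n^{-1}(\supp\rho)$ lie in one compact subset of $U$. The three maps, and the conjugated flows that define them, are supported in that subset. We extend them by the identity and regard them as maps of $J^1\bR^m$.

Now $u_n$ and $v_n$ are time-one maps of autonomous Hamiltonians compactly supported in $U$. On $U$, these Hamiltonians are the products of $(\epsilon_n\rho\mp H)\circ\varphi_n$ with a positive function, so they are non-negative near $Z$. Lemma~\ref{lem:sign} gives $Z\preceq u_n(Z)$ and $Z\preceq v_n(Z)$.

Finally, $\epsilon_n\rho\pm H\to\pm H$ in the $C^\infty$-topology with supports in $\supp\rho$, and $\varphi_n^{\pm1}\to\varphi_\infty^{\pm1}$ uniformly on compact sets. Hence $u_n\to v^{-1}$ and $v_n\to v$ uniformly. By Proposition~\ref{prop:limit}, $v(0)\in Z\cap U\subseteq\Lambda$. This says that $\psi_H^1(y)\in\varphi_\infty(\Lambda)$.
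\end{proof}

\subsection{Images of coisotropics}
It remains to recall two known facts about smooth coisotropics; see \cite[Section 4]{RZ} and \cite[Corollary 4.10]{Usher}. We include the proofs. For a submanifold $C$ and $x\in C$, put $E_x=T_xC\cap\xi_x$, and let $E_x^\perp\subseteq\xi_x$ be its $d\alpha$-orthogonal.

\begin{lemma}\label{lem:tangent}
For every submanifold $C\subseteq Y$ and every $x\in C$,
\[
E_x^\perp=\{X_H(x)\mid H\in C_c^\infty(Y),\ H|_C=0\}.
\]
In particular, $C$ is coisotropic if and only if all these vector fields $X_H$ are tangent to $C$.
\end{lemma}

\begin{proof}
As $H$ varies, $dH_x$ runs through the annihilator of $T_xC$. So $dH_x|_{\xi_x}$ runs through the annihilator of $E_x$ in $\xi_x^*$. Since $H(x)=0$, equation \eqref{eq:hamiltonian} says that $X_H(x)$ is the vector of $\xi_x$ that is $d\alpha$-dual to $-dH_x|_{\xi_x}$.
\end{proof}

\begin{lemma}\label{lem:dense}
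If $C$ is coisotropic, the union of the Legendrian submanifolds contained in $C$ is dense in $C$.
\end{lemma}

\begin{proof}
If $TC\subseteq\xi$ on an open subset of $C$, then $TC$ is both isotropic and coisotropic in $\xi$ there, so that subset is Legendrian. It therefore suffices to find a Legendrian in $C$ through any point $x$ with $T_xC\not\subseteq\xi_x$.

Let $k=\dim E_x^\perp$, so that $\dim T_xC=2m-k+1$. Choose a submanifold $P\subseteq C$ through $x$ with $T_xC=T_xP\oplus E_x^\perp$. Then $T_xP\not\subseteq\xi_x$, and $T_xP\cap\xi_x$ is a complement in $E_x$ to $E_x^\perp=\ker(d\alpha|_{E_x})$. Hence $\alpha|_P$ is a contact form near $x$, and $\dim P=2(m-k)+1$. By Darboux's theorem there is an $(m-k)$-dimensional submanifold $I\subseteq P$ through $x$ that is tangent to $\xi$.

By Lemma~\ref{lem:tangent}, choose $H_1,\dots,H_k$ vanishing on $C$ such that the vectors $X_{H_i}(x)$ form a basis of $E_x^\perp$. Along $C$, each $X_{H_i}$ lies in $TC\cap\xi$. Thus, near $(0,x)$, the map
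\[
\bR^k\times I\to Y,\qquad (t_1,\dots,t_k,w)\mapsto\psi_{H_1}^{t_1}\circ\dots\circ\psi_{H_k}^{t_k}(w)
\]
embeds an $m$-dimensional manifold into $C$. Each of its partial derivatives is the image, under a contactomorphism, of a vector tangent to $I$ or of a value of some $X_{H_i}$ on $C$. All these vectors lie in $\xi$, so the embedding is Legendrian.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $C'=\varphi_\infty(C)$, and let $H\in C_c^\infty(Y)$ vanish on $C'$. Suppose that $x$ lies on a Legendrian $\Lambda\subseteq C$. By Theorem~\ref{thm:main-flow}, the trajectory of $X_H$ through $\varphi_\infty(x)$ stays in $\varphi_\infty(\Lambda)\subseteq C'$ for a short time. So $X_H$ is tangent to $C'$ at $\varphi_\infty(x)$. By Lemma~\ref{lem:dense} such points are dense in $C'$, and by continuity $X_H$ is tangent to $C'$ everywhere. Lemma~\ref{lem:tangent} now shows that $C'$ is coisotropic.
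\end{proof}

\end{document}
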